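# Asymptotic stability of dark and black solitons for general nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the one-dimensional nonlinear Schrödinger equation on a nonzero background, with an arbitrary $C^2$ nonlinearity, we prove that every subsonic dark soliton satisfying the Vakhitov–Kolokolov condition is asymptotically stable in the energy space. This includes the black soliton, and well-ordered chains of such solitons. We assume no integrability, no smallness of the soliton and no spectral condition. In particular, all dark solitons of the defocusing quintic equation are asymptotically stable.

## 1. Introduction

### 1.1 Setting

We consider
$$iu_t+u_{xx}+f(|u|^2)u=0,\qquad f\in C^2([0,\infty);\mathbb R),\quad f(1)=0,\quad c_s^2:=-2f'(1)>0. \tag{1}$$
Put $F(\rho)=\int_\rho^1f$ and
$$A=|u|,\quad \rho=A^2,\quad \eta=1-\rho,\quad j=\operatorname{Im}(\bar uu_x),\quad e=|u_x|^2+F(\rho),\quad \mathfrak e=|u_x|^2+\eta^2 .$$
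Where $u=Ae^{i\theta}\ne0$, put $v=\theta_x=j/\rho$ and $p=j-v=-\eta v$. The energy is $E=\int e$, and the energy space is $\mathcal X=\{u\in H^1_{\rm loc}:\int\mathfrak e<\infty\}$.

We use the standard Cauchy theory ([Ga]; see also [Ch2]). Each $u_0\in\mathcal X$ gives a unique maximal solution in $u_0+C([0,T^*);H^1)$. Its energy is conserved, and $T^*=\infty$ if $\|u\|_\infty+\|u_x\|_2$ stays bounded.

**Solitons** [Ch1]. Let $\Gamma(\rho)=4\rho F(\rho)/(1-\rho)^2$, so that $\Gamma(0)=0$ and $\Gamma(1)=c_s^2$. For $|c|<c_s$, let $\rho_c$ be the largest root of $\Gamma=c^2$ in $[0,1)$. Call $c$ *admissible* if $\Gamma'(\rho_c)>0$ and, in case $c=0$, also $\rho_0=0$. This is an open condition. It covers all subsonic dark solitary waves except the stationary nonvanishing "bubbles", which are unstable (see [Ch2]).

For admissible $c$, the soliton $U_c(x-ct)$ is defined by
$$U_c''-icU_c'+f(|U_c|^2)U_c=0,\qquad U_c(0)=i\operatorname{sgn}(c)\sqrt{\rho_c},\quad U_c'(0)=\sqrt{F(\rho_c)}>0 .$$
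It satisfies
$$j=-c\eta/2,\qquad (\rho')^2=\eta^2(\Gamma(\rho)-c^2). \tag{2}$$
Its density $\rho$ is even, with $\rho'>0$ on $(0,\infty)$. The map $c\mapsto U_c$ is continuous into $W^{1,\infty}$. The functions $U_c'$ and $\eta_c=1-|U_c|^2$ decay exponentially, locally uniformly in $c$. The *black soliton* $U_0$ is real and odd. The others, called *gray*, do not vanish.

For $c\neq0$ the momentum is
$$P(c)=\int p(U_c)\,dx=c\int_{\rho_c}^1\frac{(1-\rho)\,d\rho}{\rho\sqrt{\Gamma(\rho)-c^2}}. \tag{3}$$
If $0$ is admissible, then $P(0^\pm)=\pm\pi$ [Ch2, LQ].

**Chains.** Fix $N\ge1$ and admissible speeds $c_1<\dots<c_N$. Near $c_k$, let $P_k$ be the continuous determination of the momentum. Thus $P_k=P$ if $c_k\ne0$. If $c_k=0$, then $P_k(0)=\pi$ and $P_k(c)=P(c)+2\pi\mathbf 1_{c<0}$. Our stability condition is
$$\text{$P_k$ is strictly decreasing near $c_k$.} \tag{S}$$
For smooth $f$ it follows from the Vakhitov–Kolokolov condition $P_k'(c_k)<0$. It also allows degenerate cases.

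Let $\mathcal U(\varepsilon)$ be the set of $u\in\mathcal X$ for which there are $a_k,\varphi_k$ with $a_{k+1}-a_k>1/\varepsilon$ and
$$\Big\|u'-\sum_k e^{i\varphi_k}U_{c_k}'(\cdot-a_k)\Big\|_2+\Big\|\eta-\sum_k\eta_{c_k}(\cdot-a_k)\Big\|_2+\sum_k|u(a_k)-e^{i\varphi_k}U_{c_k}(0)|<\varepsilon .$$
For $N=1$ these are the usual energy neighbourhoods of the soliton orbit.

### 1.2 Previous results

For smooth $f$, a single soliton is orbitally stable if $P'<0$ and unstable if $P'>0$. This is due to Lin [Li] for gray solitons, and to Di Menza–Gallo [DG] and Chiron [Ch2] for black ones. Le Quiniou [LQ] extended the orbital stability of black solitons to quasilinear equations.

Asymptotic stability was known in two situations.

* **The integrable Gross–Pitaevskii equation, $f=1-\rho$.** Béthuel–Gravejat–Smets [BGS2] treated gray solitons, and Gravejat–Smets [GS] the black one. Kowalczyk and Martel gave a new proof of the underlying Liouville theorem (see [HM, §1.1]). Holmer–Malik [HM] obtained quantitative estimates and strong local convergence for gray solitons. Chains with nonzero speeds are orbitally stable [BGS1]. Cuccagna–Jenkins [CJ] treated multi-solitons by inverse scattering, for regular and weighted perturbations.
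* **General $f$, with speeds close to $c_s$.** Under structural hypotheses on $f$, Berthoumieu proved asymptotic stability of these small solitons [Be2], and orbital and asymptotic stability of their chains [Be1, Be3].

To our knowledge, for nonintegrable equations the problem was open for all other speeds. For the quintic black soliton it is raised in [AC].

### 1.3 New results

**Theorem 1.** *Let $c_1<\dots<c_N$ be admissible speeds satisfying (S), one of which may be $0$. Let $\max|c_k|<\sigma_0<c_s$. For every $\varepsilon>0$ there is $\delta>0$ such that every solution of (1) with $u(0)\in\mathcal U(\delta)$ exists and stays in $\mathcal U(\varepsilon)$ for all $t\geq0$.*

*Moreover, there are admissible $c_k^+$ with $|c_k^+-c_k|<\varepsilon$, and $C^1$ functions $a_k,\varphi_k$, such that the following hold as $t\to+\infty$. Write $u_k(t)=e^{-i\varphi_k(t)}u(t,\cdot+a_k(t))$.*

1. *$a_k'(t)\to c_k^+$ and $\varphi_k'(t)\to0$.*
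2. *$u_k(t)\to U_{c_k^+}$ locally uniformly. Also $\partial_xu_k\rightharpoonup U_{c_k^+}'$ and $1-|u_k|^2\rightharpoonup\eta_{c_k^+}$ in $L^2$.*
3. *$\int_t^{t+1}\|u_k(s)-U_{c_k^+}\|_{H^1(-R,R)}^2\,ds\to0$ for every $R$.*
4. *$\sup_{|x|\le\sigma_0t}\big|\eta(t,x)-\sum_k\eta_{c_k^+}(x-a_k(t))\big|\to0$.*

Items 1 and 2 are asymptotic stability in the sense of [BGS2, GS, Be2]. Combined with the known instability results, this shows that **for smooth $f$, an admissible soliton with $P'\ne0$ is asymptotically stable if and only if $P'<0$.** We do not obtain decay rates.

**Corollary 2.** *Let $f(\rho)=\sum_{n=1}^m b_n(1-\rho^n)$, with $b_n\ge0$ not all zero. Then every $c\in(-c_s,c_s)$ is admissible and satisfies (S). Thus Theorem 1 applies to any distinct subsonic speeds.*

The spectral input needs no stability assumption. Identify $\mathbb C$ with $\mathbb R^2$, and let $J$ be the matrix of multiplication by $i$. In the moving frame, the linearization of (1) at $U=U_c$ is $Jw_t+\mathcal Lw=0$, where
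$$\mathcal Lw=w''-cJw'+f(|U|^2)w+2f'(|U|^2)(U\cdot w)U .$$
We extend $J$ and $\mathcal L$ complex-linearly to $\mathbb C^2$-valued functions.

**Theorem 3.** *Let $c$ be admissible and $\tau\in\mathbb R\setminus\{0\}$. Then $(\mathcal L+i\tau J)Z=0$ has no nonzero solution $Z\in H^2(\mathbb R;\mathbb C^2)$.*

### 1.4 Method

We start from the key idea of [LQ], which goes back to [Ch2]: pin the minimum of $|u|$, and control it by the energy and the untwisted momentum of [BGSS]. The variational analysis in [LQ] finds that the Lagrange multiplier is the speed of the soliton with the same minimum. We build in this choice from the outset. The pinned inequality then becomes a sum of squares (Lemma 7). It is local, it holds across $c=0$, and it can be summed along a chain with one multiplier per soliton. This gives orbital stability. The same localized untwisted momentum then expels the radiation and selects the final speeds.

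The compactness–rigidity scheme is that of Martel–Merle [MM], the summation over a chain follows [MMT], and momentum monotonicity comes from [BGS1, BGS2]. The earlier rigidity proofs for dark solitons rely on explicit formulas or on the small-amplitude limit. We use Theorem 3 instead.

For $c=0$, the proof of Theorem 3 is a positivity argument from infinity, like that of Collot–Germain–Pacherie [CGP] for bright solitons. See also [Ki], and [BCDM] for the good Boussinesq equation with power nonlinearities. For $c\ne0$ the eigenvalue equation is complex, and we use an invariant cone of Hermitian products.

### 1.5 Two elementary facts

Let $u$ be a bounded distributional solution of (1) with $u_x\in L^\infty_tL^2_x$. Mollifying in $x$ gives the local laws
$$\eta_t=2j_x,\qquad j_t+\partial_x\big(2|u_x|^2-\rho f-F+\tfrac12\eta_{xx}\big)=0, \tag{4}$$
and, where $u\neq0$,
$$\theta_t=\tfrac12(\log\rho)_{xx}+A_x^2/\rho-v^2+f . \tag{5}$$

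Mollifying at scale $|t-s|^{1/2}$ shows that $u$ is uniformly $\frac14$-Hölder in $(t,x)$. If $h$ is bounded in $C^{1/4}$ on a unit square, then on that square
$$\|h\|_{\infty}\le C\|h\|_{L^2}^{1/5}. \tag{6}$$

## 2. Proof of Theorem 3

Suppose that $Z\ne0$ is a solution.

**Step 1: a first-order system.** In the moving frame, put $q=2j-c\rho=\rho(2\theta_x-c)$. Equation (1) gives
$$\rho_t+q_x=0,\qquad 2\theta_t+\frac{q^2}{2\rho^2}-\frac{c^2}2-2f(\rho)-\frac{2A_{xx}}A=0,$$
the second where $u\neq0$. The soliton has $q=-c$. In the rest of this section, $\rho=|U_c|^2$.

Let $r,\dot q,\psi$ be the first variations of $\rho,q,2\theta$ in the direction $Z$. In particular $r=2U\cdot Z$ and $\psi=2JU\cdot Z/\rho$. Set $Y=-\dot q/(i\tau)$. Then $Y'=r$ on $\mathbb R$, and $Y,Y',Y'',\psi$ tend to $0$ at $\pm\infty$. With the real function $\gamma=-c\tau/\rho^2$, the linearized equations on $x\ne0$ are
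$$\psi'=-\frac{i\tau Y}{\rho}+\frac{cY'}{\rho^2},\qquad \mathcal SY'=-i\tau\psi+i\gamma Y, \tag{7}$$
where
$$\mathcal Sr=-\rho^{-1}\big(\rho(r/\rho)'\big)'-\big(2f'(\rho)+c^2\rho^{-3}\big)r .$$
The operator $\mathcal S$ is $-\partial_x\rho^{-1}\partial_x$ plus a real potential. Differentiating the stationary equation gives $\mathcal S\rho'=0$. Define
$$y_1=Y,\qquad y_2=-\frac{Y'}{\rho'},\qquad y_3=\frac{Y''\rho'-Y'\rho''}{\rho},\qquad y_4=-i\tau\psi .$$
Then $\rho'\mathcal SY'=-y_3'$. With $D=-d/dx$, system (7) becomes
$$Dy_1=\rho'y_2,\qquad Dy_2=\frac{\rho}{\rho'^2}y_3,\qquad Dy_3=\rho'(y_4+i\gamma y_1),\qquad Dy_4=\frac{\tau^2}{\rho}y_1+i\gamma\rho'y_2 . \tag{8}$$

Write $h_{kl}=\operatorname{Re}(\bar y_ky_l)$. Both $\operatorname{Im}(\bar y_1y_4)$ and $\operatorname{Im}(\bar y_2y_3)$ have $D$-derivative $\rho'\operatorname{Im}(\bar y_2y_4)+\gamma\rho'h_{12}$. Both vanish at $+\infty$. Hence
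$$\operatorname{Im}(\bar y_1y_4)=\operatorname{Im}(\bar y_2y_3)\qquad(x>0). \tag{9}$$

**Step 2: all $h_{kl}$ are positive for large $x$.** Put $\kappa_0=\sqrt{c_s^2-c^2}$. As a first-order system for $(Y,Y',Y'',\psi)$, (7) has coefficients that converge exponentially at $+\infty$. The limit system has a solution with $Y=e^{-\kappa x}$ exactly when
$$\kappa^4-\kappa_0^2\kappa^2=\tau^2-2ic\tau\kappa . \tag{10}$$

For $\kappa=-ik$ this is the real quartic equation $\Omega(k)^2=(\tau-ck)^2$, where $\Omega(k)=k\sqrt{k^2+c_s^2}$. On $\mathbb R$ we have $\Omega'\ge c_s>|c|$. So each factor $\Omega\pm(\tau-ck)$ has exactly one real zero, which is simple. These two zeros differ because $\tau\ne0$. The other two roots $k$ are nonreal and conjugate.

Thus (10) has four simple roots, and exactly one of them, $\kappa=\alpha+i\beta$, has $\alpha>0$. By Levinson's theorem [CL, Ch. 3], the system has a basis of solutions asymptotic to the four exponential solutions of the limit system. Our solution is nonzero and tends to zero, so it is a multiple of the one attached to $\kappa$. Also $\rho''/\rho'\to-\kappa_0$, by (2). After multiplying $Z$ by a constant, we therefore have
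$$e^{\kappa x}\big(y_1,\ \rho'y_2,\ y_3/\rho',\ y_4\big)\to(\zeta_1,\dots,\zeta_4)=\big(1,\ \kappa,\ \kappa(\kappa-\kappa_0),\ \tau^2/\kappa-ic\tau\big).$$

Divide (10) by $\kappa$ and take real parts. This gives $\alpha^2-3\beta^2-\kappa_0^2=\tau^2/|\kappa|^2>0$. Hence $\alpha>\kappa_0$, and
$$\operatorname{Re}\zeta_3=\alpha(\alpha-\kappa_0)-\beta^2\ge\tfrac12(\alpha^2-\kappa_0^2)-\beta^2>0,\qquad \operatorname{Im}\zeta_3=\beta(2\alpha-\kappa_0).$$
Moreover $\operatorname{Re}\zeta_4>0$, and (9) gives $\operatorname{Im}\zeta_4=|\kappa|^2\beta$. So all the $\zeta_k$ have positive real part, and their imaginary parts are nonnegative multiples of $\beta$. It follows that $\operatorname{Re}(\bar\zeta_k\zeta_l)>0$, which proves the claim.

**Step 3: an invariant cone.** By (8),
$$\begin{aligned}
Dh_{12}&=\rho'|y_2|^2+\tfrac{\rho}{\rho'^2}h_{13},\\
Dh_{13}&=\rho'(h_{23}+h_{14}),\\
D(h_{23}+h_{14})&=\tfrac{\rho}{\rho'^2}|y_3|^2+\tfrac{\tau^2}{\rho}|y_1|^2+2\rho'h_{24},\\
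Dh_{24}&=\tfrac{\rho}{\rho'^2}h_{34}+\tfrac{\tau^2}{\rho}h_{12}.
\end{aligned}$$
All terms containing $\gamma$ have cancelled.

Let $(x_0,\infty)\subset(0,\infty)$ be the largest half-line on which $h_{34}>0$. The four quantities differentiated above are positive for large $x$. As long as they are positive and $x>x_0$, they increase when $x$ decreases. So they are positive and decreasing on all of $(x_0,\infty)$.

Suppose $x_0>0$. At $x_0$ we have $h_{13}>0$, $h_{24}>0$ and $h_{34}=0$. Thus $y_3\ne0$, and $y_4=isy_3$ with $s$ real. By (9),
$$h_{24}=-s\operatorname{Im}(\bar y_2y_3)=-s\operatorname{Im}(\bar y_1y_4)=-s^2h_{13}\le0,$$
a contradiction. Hence $x_0=0$ and $h_{13}(0^+)>0$.

**Step 4: matching at $0$.** On $x>0$, the vector $(y_1,y_2,-y_3,-y_4)(-x)$ solves (8) with $\tau$ replaced by $-\tau$. The same argument gives $h_{13}(0^-)<0$.

But $y_1$ and $y_3$ are continuous at $0$. This is clear if $c\neq0$. If $c=0$, then $U$ is real, $r=2UZ_1$, and $y_3=4(Z_1'U'-Z_1U'')$. This contradiction proves the theorem. ∎

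## 3. A Liouville theorem

**Theorem 4.** *Let $c_0$ be admissible and $K,\nu>0$. There is $\delta>0$ with the following property. Let $u$ be a continuous distributional solution of (1) on $\mathbb R^2$, and let $a$ be Lipschitz with $|a'-c_0|\le\delta$. Suppose that for all $t,y$,*
$$\|u(t)\|_\infty+\|u_x(t)\|_2\le K,\qquad \int_t^{t+1}\!\!\int_y^{y+1}\mathfrak e\le Ke^{-\nu|y-a(t)|}, \tag{11}$$
$$\inf_\varphi\sup_{|x|\le1/\delta}|u(t,x+a(t))-e^{i\varphi}U_{c_0}(x)|\le\delta . \tag{12}$$
*Then $u=e^{i\varphi}U_c(x-ct-x_0)$ for some constants $\varphi,x_0$ and an admissible $c$ with $|c-c_0|\le\delta$.*

We first prove a weighted estimate for the operator $\mathcal L$ at $U=U_{c_0}$. Put
$$\omega(x)=\cosh\mu x,\qquad \|w\|_*=\sup_s\|w\|_{L^2((s,s+1)\times\mathbb R)},\qquad [w]=\|\omega w\|_*+\|\omega w_x\|_* .$$

**Lemma 5.** *For every small $\mu>0$ there are $C,R$ such that, whenever $[w]<\infty$,*
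$$[w]\le C\|\omega(J\partial_t+\mathcal L)w\|_*+C\|\mathbf 1_{|x|\le R}\,w\|_* . \tag{13}$$
*Moreover, if $[w]<\infty$ and $(J\partial_t+\mathcal L)w$ is independent of $t$, then $w$ is independent of $t$.*

*Proof.* After a constant rotation, each limit $\mathcal P_\pm$ of $J\partial_t+\mathcal L$ at $\pm\infty$ equals $J(\partial_t-c_0\partial_x)+\partial_x^2-\operatorname{diag}(c_s^2,0)$. Conjugation by $e^{\pm\mu x}$ moves the spatial frequency to $k=\xi\pm i\mu$. The determinant of the symbol is
$$\big(\Omega(k)-(\tau-c_0k)\big)\big(\Omega(k)+(\tau-c_0k)\big).$$

We have $\Omega'(\xi)\ge\sqrt{\xi^2+c_s^2}$, and $\Omega''$ is bounded on $|\operatorname{Im}k|\le c_s/2$. So, for fixed small $\mu$, the imaginary part of each factor has modulus at least
$$\mu\big(\sqrt{\xi^2+c_s^2}-|c_0|\big)-C\mu^2\gtrsim\langle\xi\rangle .$$
The larger factor has modulus at least $\max(|\Omega|,|\tau-c_0k|)\gtrsim\langle\xi\rangle^2+|\tau-c_0k|$, which dominates the entries of the symbol. Hence the inverse symbol is $O(\langle\xi\rangle^{-1})$. By Plancherel,
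$$\|e^{\pm\mu x}w\|_{L^2_tH^1_x}\le C\|e^{\pm\mu x}\mathcal P_\pm w\|_{L^2(\mathbb R^2)}$$
whenever $e^{\pm\mu x}w\in L^2(\mathbb R^2)$.

Suppose first that $\omega w,\omega w_x\in L^2(\mathbb R^2)$. Apply this estimate to $\chi_\pm w$, where $\chi_\pm=1$ for $\pm x\ge0$, $\chi_\pm=0$ for $\pm x\le-L$, and $|\chi_\pm'|+|\chi_\pm''|\le C/L$. Since $e^{\pm\mu x}\le2\omega$, the commutators are absorbed for $L$ large. On the support of $\chi_\pm$, the potential $J\partial_t+\mathcal L-\mathcal P_\pm$ is small outside a compact set. This proves (13) with $L^2(\mathbb R^2)$ norms.

For general $w$, apply that version to $\operatorname{sech}(\epsilon(t-s))w$. Absorb the commutator by fixing $\epsilon$ small, and take the supremum over $s$. This gives (13).

For the last assertion, let $H^m_\omega=\{Z:\omega Z\in H^m\}$ and $B(\tau)=\mathcal L+i\tau J:H^2_\omega\to H^0_\omega$. Applying (13) to $e^{i\tau t}Z(x)$, and using the equation for $Z''$, gives
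$$\|Z\|_{H^2_\omega}\le C_\tau\big(\|B(\tau)Z\|_{H^0_\omega}+\|Z\|_{L^2(-R,R)}\big).$$
By Theorem 3 and Rellich's theorem, $B(\tau)$ is bounded below for each $\tau\neq0$. It therefore has the left inverse $(B^*B)^{-1}B^*$, which is smooth in $\tau\ne0$.

For $\phi\in C_c^\infty(\mathbb R)$, the time convolution $z=\phi'*w$ solves $(J\partial_t+\mathcal L)z=0$. It is bounded in $H^1_\omega$ together with its time derivatives, hence in $H^2_\omega$. Its Fourier transform in time is an $H^2_\omega$-valued tempered distribution with $B(\tau)\hat z=0$. Multiplying by the left inverse gives $\operatorname{supp}\hat z\subset\{0\}$. So the bounded function $z$ is constant in time. It is also the derivative of the bounded function $\phi*w$, so $z=0$. Since $\phi$ is arbitrary, $w_t=0$. ∎

*Proof of Theorem 4.* Suppose there are counterexamples $(u_n,a_n)$ with $\delta_n\to0$.

**Step 1: limits at infinity.** On a unit square $\Sigma$, let $m(t)$ be the spatial average of $u_n$ against a smooth bump. By (1) and $|f(\rho)|\le C|\eta|$, the oscillation of $m$ is at most $C(\iint_\Sigma\mathfrak e)^{1/2}$. Poincaré's inequality and (6) then give $\operatorname{osc}_\Sigma u_n\le C(\iint_\Sigma\mathfrak e)^{1/10}$.

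Sum over adjacent squares and use (11). We obtain unimodular constants $\ell_n^\pm$, independent of time, such that
$$|u_n(t,x+a_n(t))-\ell_n^\pm|\le Ce^{-\nu|x|/10}\qquad(\pm x\ge0). \tag{14}$$
Rotate $u_n$ so that $\ell_n^-=U(-\infty)$. Then (12) and (14) show that $u_n(t,x+a_n(t))\to U(x)$ uniformly on $\mathbb R^2$.

**Step 2: the centre of mass moves uniformly.** Let $M_n=\int\eta(u_n)\,dx$ and $X_n(t)=\int x\,\eta(u_n)\,dx$. By (4), $M_n$ is constant, and
$$\eta_{tt}=-\partial_x^2\big(4|u_x|^2-2\rho f-2F+\eta_{xx}\big).$$
The functions $|u_x|^2,\rho f,F,\eta$ are bounded in $L^1_x$, by (11) and (14). Testing against $x$ times a cutoff at scale $L\to\infty$ gives $X_n''=0$. Write $X_n(t)/M_n=c_nt+x_n$.

By Step 1 and dominated convergence, $M_n\to\int\eta_{c_0}>0$ and $\sup_t|a_n(t)-c_nt-x_n|\to0$. In particular $|c_n-c_0|\le\delta_n$. The function $\Psi_n(t,x)=u_n(t,x+c_nt+x_n)$ tends to $U$ uniformly, and
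$$\int x\,(1-|\Psi_n(t,x)|^2)\,dx=0\qquad\text{for all }t. \tag{15}$$

**Step 3: linearization.** Rotate $\Psi_n$ by a phase tending to $0$, so that $\ell_n^-=U_{c_n}(-\infty)$. Then $\ell_n^+=e^{i\gamma_n}U_{c_n}(+\infty)$ with $\gamma_n\to0$. Let $\chi$ be smooth, equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. Set
$$V_n=e^{i\gamma_n\chi}U_{c_n},\qquad w_n=\Psi_n-V_n .$$
For a fixed small $\mu$, (11) and (14) give $[w_n]<\infty$.

We have $V_n''-ic_nV_n'+f(|V_n|^2)V_n=\gamma_nh_n$, where $h_n$ is supported in $[-1,1]$ and tends uniformly to $\mathcal L(\chi JU)$. Therefore
$$(J\partial_t+\mathcal L)w_n=(c_n-c_0)J\partial_xw_n+o(1)|w_n|-\gamma_nh_n,$$
with $o(1)$ uniform on $\mathbb R^2$. Lemma 5 gives
$$[w_n]\le Cm_n,\qquad m_n:=\|\mathbf 1_{|x|\le R}\,w_n\|_*+|\gamma_n| .$$
Here $m_n>0$, since $u_n$ is a counterexample.

Translate in time so that $\|w_n\|_{L^2((0,1)\times(-R,R))}+|\gamma_n|\ge m_n/2$. The sequence $w_n/m_n$ is locally bounded in $L^2_tH^1_x$, and its time derivative is locally bounded in $L^2_tH^{-1}_x$. By the Aubin–Lions lemma, along a subsequence, $w_n/m_n\to w$ in $L^2_{\rm loc}$ and $\gamma_n/m_n\to\gamma_*$. The limit satisfies
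$$(w,\gamma_*)\ne(0,0),\qquad [w]<\infty,\qquad (J\partial_t+\mathcal L)(w+\gamma_*\chi JU)=0 .$$

**Step 4: the limit vanishes.** By Lemma 5, $w$ is independent of $t$. So $w+\gamma_*\chi JU$ solves $\mathcal LZ=0$ and decays exponentially at $-\infty$. The limit system there has exponents $0,0,\pm\kappa_0$. By roughness of exponential dichotomies [Co], the exponentially decaying solutions form a line, which is spanned by $U'$.

Hence $w+\gamma_*\chi JU=bU'$ for some $b\in\mathbb R$. Letting $x\to+\infty$ gives $\gamma_*=0$.

Since $|V_n|$ is even, (15) says that $\int x\,(\Psi_n+V_n)\cdot w_n\,dx=0$. Divide by $m_n$, integrate over $t\in(0,1)$, and pass to the limit using $[w_n]\le Cm_n$. This gives
$$0=b\int x\,(|U|^2)'\,dx=b\int\eta_{c_0}.$$
So $b=0$, and $(w,\gamma_*)=(0,0)$. This is a contradiction. ∎

## 4. The localized untwisted momentum

From now on $c_1,\dots,c_N$ and $\sigma_0$ are as in Theorem 1. Fix $\sigma\in(\sigma_0,c_s)$.

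### 4.1 Centres

On $\mathcal U(\varepsilon)$, $\varepsilon\le1$, the quantity $\|u\|_\infty+\int\mathfrak e$ is bounded. As $\varepsilon\to0$, uniformly on $\mathcal U(\varepsilon)$,
$$e^{-i\varphi_k}u(\cdot+a_k)\to U_{c_k}\ \text{ in }H^1_{\rm loc},\qquad \Big\|\eta-\sum_k\eta_{c_k}(\cdot-a_k)\Big\|_\infty\to0 . \tag{16}$$
In particular, $u$ determines the $a_k$ up to $o(1)$.

Fix a nonzero odd $g\in C_c^\infty$ with $g\ge0$ on $(0,\infty)$. Then $\int\eta_cg=0$ and $\int\eta_cg'>0$. So there is $r_0>0$ such that, for small $\varepsilon$, the function $a\mapsto\int\eta(x)g(x-a)\,dx$ has exactly one zero within distance $r_0$ of $a_k$. This zero is $a_k+o(1)$. From now on $a_k$ denotes this zero, and (16) still holds.

Let $u(t)$ be a solution that lies in $\mathcal U(\varepsilon)$ on a time interval, with $\varepsilon\le\varepsilon_0$ and $\varepsilon_0$ small. By (4) and the implicit function theorem, $a_k$ is $C^1$ and
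$$a_k'=-\frac{2\int j\,g'(x-a_k)\,dx}{\int\eta\,g'(x-a_k)\,dx}. \tag{17}$$
By (2) and (16), $a_k'=c_k+o(1)$ as $\varepsilon\to0$. We may therefore assume that, for a fixed $b_0>0$,
$$|a_k'|\le\sigma_0-b_0,\qquad a_{k+1}'-a_k'\ge b_0 . \tag{18}$$

### 4.2 The momentum flux

By (4) and (5), where $u\ne0$ we have $p_t+\partial_x(\mathcal F+\mathcal G_{xx})=0$, with
$$\mathcal F=(2+\rho^{-1})A_x^2+(2\rho-1)v^2+\eta f-F,\qquad \mathcal G=\tfrac12\big(\eta+\log(1-\eta)\big).$$
As $\eta\to0$, both $F$ and $\eta f-F$ equal $c_s^2\eta^2/4+o(\eta^2)$, and $\mathcal G=O(\eta^2)$. Since $\sigma<c_s$, there are $\eta_*,\lambda,\nu>0$ such that
$$e-sp\ge\lambda\mathfrak e,\qquad \mathcal F-sp-\nu^2|\mathcal G|\ge\lambda\mathfrak e\qquad\text{if }|\eta|\le\eta_*,\ |s|\le\sigma . \tag{19}$$
We take $\eta_*<\min_k\eta_{c_k}(1)$. By (16), there is $R_0\ge2$ such that $|\eta|\le\eta_*$ outside the *cores* $|x-a_k|\le R_0$.

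### 4.3 Untwisting

If no $c_k$ is zero, then $|u|$ is bounded below, and we set $\tilde p=p$.

Suppose that $c_k=0$. Then $|u|$ is bounded below on $\{|x-a_k(t)|\ge\frac12\}$. On each of the two components of this set, choose a phase $\theta$ that is continuous in $(t,x)$. By (16) and continuity in time, we can arrange that $\theta(t,a_k+1)-\theta(t,a_k-1)$ stays close to $-\pi$.

Fix $\zeta\in C_c^\infty(-2,2)$ with $\zeta\geq0$ and $\zeta=1$ on $[-1,1]$. Fix $\phi\in C_c^\infty(1,2)$ with $\int\phi=1$. Define
$$\bar\theta(t)=\int\theta\,\phi(x-a_k)\,dx,\qquad \Theta=\bar\theta+(1-\zeta(x-a_k))(\theta-\bar\theta),\qquad \tilde p=j-\Theta_x .$$
Then $\tilde p=p$ for $|x-a_k|\ge2$, and $\tilde p$ is bounded in $L^1\cap L^2$. If $[x_-,x_+]$ contains the $k$-th core, then
$$\int_{x_-}^{x_+}\tilde p=\int_{x_-}^{x_+}j-\theta(x_+)+\theta(x_-). \tag{20}$$

We will use the following continuity property, valid for every $k$. Suppose that $u_n\in\mathcal U(\varepsilon_0)$, that the gaps between centres tend to infinity, and that $u_n(\cdot+a_k)\to V$ locally uniformly. The derivatives then converge weakly, so
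$$\tilde p(u_n)(\cdot+a_k)\rightharpoonup\tilde p(V)\ \text{ in }L^2. \tag{21}$$
Here $\tilde p(V)$ is $p(V)$ if $c_k\ne0$, and is given by the construction above, with centre $0$, if $c_k=0$. By (20) and our choice of phases,
$$\int\tilde p(U_c)=P_k(c)\qquad\text{for $c$ near $c_k$}. \tag{22}$$
Indeed, the true phase increment of $U_c$ across $[-1,1]$ tends to $\mp\pi$ as $c\to0^\pm$.

Put
$$\Phi(x)=\frac1{1+e^{-\nu x}},\qquad Q(t,y)=\int\Phi(x-y)\,\tilde p\,dx,\qquad d(t,y)=\min_k|y-a_k(t)| .$$

**Lemma 6.** *The integral $\int\tilde p$ is conserved, and $|Q|\le C$. If $y(t)$ is Lipschitz with $|y'|\le\sigma$, then*
$$\frac d{dt}Q(t,y(t))\ge\lambda\int\Phi'(x-y(t))\,\mathfrak e\,dx-Ce^{-\nu d(t,y(t))}. \tag{23}$$
*The constants do not depend on the solution or on $\varepsilon\le\varepsilon_0$.*

*Proof.* When $c_k=0$, we have
$$\Theta_t=(1-\zeta)\theta_t+\zeta\bar\theta'+a_k'\zeta'(\theta-\bar\theta).$$
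By (5), $\bar\theta'$ is bounded. Also $\theta-\bar\theta$ is bounded on the support of $\zeta'$. So in all cases (4) and (5) give
$$\tilde p_t+\partial_x(\tilde{\mathcal F}+\tilde{\mathcal G}_{xx})=0\quad\text{on }\mathbb R,$$
where $\tilde{\mathcal F},\tilde{\mathcal G}$ are bounded in $L^1(\mathbb R)$ and equal $\mathcal F,\mathcal G$ outside the cores. This proves the conservation, and gives
$$\frac d{dt}Q=\int\Phi'(\tilde{\mathcal F}-y'\tilde p)+\Phi'''\tilde{\mathcal G}.$$
Outside the cores, use $|\Phi'''|\le\nu^2\Phi'$ and (19). On the cores, use $\Phi'(x-y)\le Ce^{-\nu d(t,y)}$. ∎

## 5. The pinned inequality and orbital stability

Let
$$W_s(A)=F(\rho)-\frac{s^2\eta^2}{4\rho}=\frac{\eta^2(\Gamma(\rho)-s^2)}{4\rho},\qquad S_k(s)=E(U_s)-sP_k(s).$$

**Lemma 7.** *Let $u\in\mathcal U(\varepsilon_0)$, and let $z$ minimize $|u|$ on the $k$-th core. There is an admissible speed $s=s_k$ with $\rho_s=|u(z)|^2$ and the following property. For every interval $I=[x_-,x_+]$ that contains the $k$-th core and meets no other,*
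$$\int_I(e-s\tilde p)\ge S_k(s)+\mathcal D_k-C\big(\eta(x_-)^2+\eta(x_+)^2\big),$$
*where*
$$\mathcal D_k=\int_I\Big(A_x-\operatorname{sgn}(x-z)\sqrt{W_s(A)}\Big)^2+\int_{I\cap\{u\ne0\}}\rho\Big(v+\frac{s\eta}{2\rho}\Big)^2 .$$
*Moreover $s_k\to c_k$ uniformly as $\varepsilon_0\to0$.*

*Proof.* By (16), $|u(z)|^2$ is close to $\rho_{c_k}$. So there is $s$ near $c_k$ with $\rho_s=|u(z)|^2$. It is unique if $c_k\ne0$, and unique up to sign if $c_k=0$.

By the choice of $\eta_*$, the point $z$ minimizes $|u|$ on $I$. Thus $\rho_s\le\rho\le1+o(1)$ on $I$, and so $W_s(A)\ge0$ there. This is where the minimum is pinned.

Suppose that $u$ does not vanish on $I$. Then
$$e-sp=\big(A_x\mp\sqrt{W_s(A)}\big)^2+\rho\Big(v+\frac{s\eta}{2\rho}\Big)^2\pm2\sqrt{W_s(A)}\,A_x .$$
Use the upper sign for $x>z$ and the lower sign for $x<z$. The last term integrates to
$$4\int_{\sqrt{\rho_s}}^1\sqrt{W_s(A)}\,dA+O\big(\eta(x_-)^2+\eta(x_+)^2\big).$$
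For $U_s$ both squares vanish, so
$$E(U_s)-sP(s)=4\int_{\sqrt{\rho_s}}^1\sqrt{W_s(A)}\,dA=\int_{\rho_s}^1\frac{1-\rho}{\rho}\sqrt{\Gamma(\rho)-s^2}\,d\rho . \tag{24}$$
This proves the lemma when $c_k\ne0$. If $u(z)=0$, then $s=0$, and the same computation applies because $|u_x|^2=A_x^2+\mathbf 1_{u\ne0}\,\rho v^2$ almost everywhere.

It remains to treat $c_k=0$ and $u(z)\ne0$. By (20), $\int_I\tilde p=\int_Ip-2\pi m$, for an integer $m$ independent of $I$. Thus
$$\int_I(e-s\tilde p)=\int_I(e-sp)+2\pi ms .$$
If $m\ge0$, choose $s>0$. Then $2\pi ms\ge0$ and $P_k(s)=P(s)$. If $m\le-1$, choose $s<0$. Then $2\pi ms\ge-2\pi s$ and $P_k(s)=P(s)+2\pi$. In both cases the inequality follows. ∎

By (3) and (24), $S_k$ is continuous and $S_k'=-P_k$. So (S) gives, for $s\neq c_k$ near $c_k$,
$$H_k(s):=S_k(s)+sP_k(c_k)-E(U_{c_k})=\int_{c_k}^s\big(P_k(c_k)-P_k(c)\big)\,dc>0 . \tag{25}$$
We take $\varepsilon_0$ so small that the $s_k$ lie in disjoint compact subintervals of $(-\sigma,\sigma)$ on which (25) holds.

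**Proposition 8.** *For every $\varepsilon\in(0,\varepsilon_0)$ there is $\delta>0$ such that, if $u(0)\in\mathcal U(\delta)$, then $u(t)$ exists and lies in $\mathcal U(\varepsilon)$ for all $t\ge0$.*

*Proof.* A solution continues as long as it stays in $\mathcal U(\varepsilon)$. Suppose the statement is false. Then there are solutions with $u_n(0)\in\mathcal U(\delta_n)$, $\delta_n\to0$, that first leave $\mathcal U(\varepsilon)$ at times $T_n$. They lie in $\mathcal U(\varepsilon_0)$ on $[0,T_n]$. We mostly omit the index $n$, and $o(1)$ now refers to $n\to\infty$.

**Step 1: the defects tend to zero.** For $1\le k<N$, let $y_k=(a_k+a_{k+1})/2$ and $Q_k(t)=Q(t,y_k(t))$. Let $Q_0=\int\tilde p$ and $Q_N=0$. By the definition of $\mathcal U(\delta_n)$ and (22),
$$E=\sum_kE(U_{c_k})+o(1),\qquad Q_k(0)=\sum_{l>k}P_l(c_l)+o(1).$$
Put $\Delta_k=Q_k(T_n)-Q_k(0)$. By (18) and Lemma 6, $\Delta_0=\Delta_N=0$ and $\Delta_k\ge-o(1)$.

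At time $T_n$, take the speeds $s_k$ of Lemma 7 and set
$$s(x)=s_1+\sum_{k=1}^{N-1}(s_{k+1}-s_k)\Phi(x-y_k)\in[s_1,s_N].$$
Then
$$\int s(x)\tilde p\,dx=\sum_ks_kP_k(c_k)+\sum_{k=1}^{N-1}(s_{k+1}-s_k)\Delta_k+o(1). \tag{26}$$

Let $L=1/(8\delta_n)$. Since $\|\eta\|_2\le C$, there are intervals $I_k\ni a_k$ whose endpoints are at distance between $L$ and $2L$ from $a_k$ and satisfy $\eta^2\le C/L$. On $I_k$ we have $s(x)=s_k+o(1)$ uniformly. Outside $\bigcup I_k$ we have $e-s(x)\tilde p\ge0$, by (19). So Lemma 7 gives
$$E-\int s(x)\tilde p\,dx\ge\sum_k\big(S_k(s_k)+\mathcal D_k\big)-o(1).$$
Adding (26), we obtain
$$\sum_k\big(H_k(s_k)+\mathcal D_k\big)+\sum_{k=1}^{N-1}(s_{k+1}-s_k)\Delta_k\le o(1).$$
Hence $s_k\to c_k$, $\mathcal D_k\to0$ and $\Delta_k\to0$.

**Step 2: the limit profiles.** Along a subsequence, $u_n(T_n,\cdot+a_k)\to V_k\in\mathcal X$ locally uniformly, with weak convergence of the derivatives. We have $\min|V_k|^2=\rho_{c_k}$.

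Since $\mathcal D_k\to0$, the modulus $|V_k|$ is nonincreasing to the left of a minimum point and nondecreasing to its right. So it attains its minimum on a compact interval, of length $l_k\ge0$. Outside this interval we can pass to the limit in both squares of $\mathcal D_k$, which gives
$$A_x=\pm\sqrt{W_{c_k}(A)},\qquad v=-c_k\eta/(2\rho).$$
Thus $V_k$ consists of the two halves of $U_{c_k}$, each translated and rotated, separated by a plateau of length $l_k$. These are the profiles that appear in [Ch2, LQ]. In particular,
$$E(V_k)\ge E(U_{c_k})+l_kF(\rho_{c_k}),\qquad F(\rho_{c_k})>0 .$$

For $R\ge R_0$, weak convergence and (19) give
$$E\ge\sum_k\int_{-R}^R\Big(e(V_k)+|\partial_xu_n(T_n,\cdot+a_k)-V_k'|^2\Big)+\lambda\int_{d(T_n,x)>R}\mathfrak e-o(1).$$
The left side tends to $\sum E(U_{c_k})$. Let $n\to\infty$ and then $R\to\infty$. We find that $l_k=0$, that the convergence is strong in $H^1_{\rm loc}$, and that
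$$\lim_{R\to\infty}\limsup_{n\to\infty}\int_{d(T_n,x)>R}\mathfrak e=0 . \tag{27}$$

If $c_k\ne0$, continuity forces the two halves of $V_k$ to have the same rotation.

If $c_k=0$, then $V_k=e^{i\theta_\pm}|U_0(\cdot-z)|$ for $\pm(x-z)>0$. By (20), (21) and (27), $Q_{k-1}(T_n)-Q_k(T_n)$ tends to $\theta_--\theta_+$ modulo $2\pi$. Since $\Delta_{k-1},\Delta_k\to0$, it also tends to $P_k(0)=\pi$.

In both cases $V_k$ is a translate and rotation of $U_{c_k}$. Together with (27), this gives $u_n(T_n)\in\mathcal U(\varepsilon)$ for large $n$, a contradiction. ∎

## 6. Proof of Theorem 1

By Proposition 8, we may assume that $u(t)\in\mathcal U(\varepsilon)$ for all $t\ge0$, with $\varepsilon$ as small as we wish.

**Step 1: radiation leaves the cone.** Keep the midpoints $y_k(t)$ for $1\le k<N$. Put $y_0=-\sigma_0t$, $y_N=\sigma_0t$, $a_0=-\infty$ and $a_{N+1}=+\infty$. By (18), for large $t$,
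$$a_k<y_k<a_{k+1},\qquad |y_k|\le\sigma_0t,\qquad d(t,y_k(t))\ge b_0t/3 .$$
By Lemma 6, $Q(t,y_k(t))$ is bounded, and nondecreasing up to an integrable error. So it has a limit $q_k$.

We claim that, as $T\to\infty$, uniformly for $|y|\le\sigma_0T$ with $a_k(T)\le y\le a_{k+1}(T)$,
$$|Q(T,y)-q_k|+\int_T^{T+1}\!\!\int_y^{y+1}\mathfrak e\le Ce^{-\nu d(T,y)}+o(1), \tag{28}$$
with $C$ independent of $\varepsilon$.

Suppose that $y\le y_k(T)$, the other case being symmetric. Consider the path
$$y(t)=\min\{y_k(t),\ y+\sigma|t-T|\},\qquad t\ge T':=\frac{\sigma-\sigma_0}{\sigma+\sigma_0}\,T .$$
It passes through $(T,y)$. It coincides with $y_k(t)$ at $t=T'$ and for all large $t$. Along it,
$$d(t,y(t))\ge\min\{b_0t/3,\ d(T,y)+(\sigma-\sigma_0)|t-T|\}.$$
So the error term in (23) has integral at most $Ce^{-\nu d(T,y)}+o(1)$.

Up to this error, integrating (23) over $[T',T]$ gives $Q(T,y)\ge q_k$. Integrating over $[T,\infty)$ gives
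$$q_k\ge Q(T,y)+C^{-1}\int_T^{T+1}\!\!\int_y^{y+1}\mathfrak e .$$
This proves (28).

**Step 2: all limits are solitons.** Fix $k$ and a sequence $t_n\to\infty$. By Arzelà–Ascoli, along a subsequence,
$$u^n(t,x):=u(t_n+t,\,a_k(t_n)+x)\to\tilde u(t,x),\qquad a_k(t_n+t)-a_k(t_n)\to\tilde a(t),$$
locally uniformly. The limit $\tilde u$ solves (1) on $\mathbb R^2$.

By (28) and lower semicontinuity, $(\tilde u,\tilde a)$ satisfies (11), with $K$ and $\nu$ independent of $\varepsilon$. By (16) and (17), it satisfies the other hypotheses of Theorem 4 with $c_0=c_k$, provided that $\varepsilon$ is small. Hence
$$\tilde u=e^{i\varphi}U_c(x-ct-x_0),$$
with $c$ as close to $c_k$ as we wish. By (16), $x_0$ is small. The condition defining the centre passes to the limit, and it forces $x_0=0$. Then (2) and (17) give $a_k'(t_n)\to c$.

**Step 3: the speed is unique.** By (21),
$$Q(t_n,a_k(t_n)-R)-Q(t_n,a_k(t_n)+R)\to\int\big(\Phi(x+R)-\Phi(x-R)\big)\tilde p(U_c)\,dx .$$
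Use (28) and (22), and let $R\to\infty$. This gives
$$P_k(c)=q_{k-1}-q_k .$$
By (S), this determines $c=:c_k^+$ independently of the sequence. Therefore $a_k'(t)\to c_k^+$.

**Step 4: conclusion.** Let
$$M(t)=\int u(t,x+a_k(t))\,\overline{U_{c_k^+}(x)}\,\zeta(x)\,dx .$$
This function is $C^1$, and it stays away from $0$ by (16). Let $\varphi_k$ be a continuous argument of $M$. Along any subsequence from Step 2, we have $e^{i\varphi_k(t_n)}\to e^{i\varphi}$. By (1) and the soliton equation, we also have $M'(t_n)\to0$. Since $(t_n)$ was arbitrary and $\int\mathfrak e$ is bounded, items 1 and 2 follow.

For item 3, pass to a further subsequence so that $|u^n_x|^2\rightharpoonup|\tilde u_x|^2+\mathfrak m$, where $\mathfrak m\ge0$ is a measure on $\mathbb R^2$. Both $u^n$ and $\tilde u$ satisfy the second law in (4), and all its other terms converge. Hence $\partial_x\mathfrak m=0$. Since $\mathfrak m$ is finite on each strip $[-T,T]\times\mathbb R$, it vanishes. So $u^n_x\to\tilde u_x$ strongly in $L^2_{\rm loc}(\mathbb R^2)$. With item 1, this gives item 3.

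Finally, (6) and (28) give
$$|\eta(t,x)|\le C\big(e^{-\nu d(t,x)}+o(1)\big)^{1/10}\qquad\text{uniformly for }|x|\le\sigma_0t .$$
Together with item 2, this gives item 4. ∎

## 7. Proof of Corollary 2

By Taylor's formula,
$$\Gamma(\rho)=4\rho\int_0^1(1-s)\,(-f')(1-s+s\rho)\,ds .$$
This is a polynomial with nonnegative coefficients, and $\Gamma'(0)>0$. So every $|c|<c_s$ is admissible.

The function $t\mapsto\log\Gamma(e^t)$ is convex, so $\rho\Gamma'/\Gamma$ is nondecreasing. Hence $G=(1-\rho)\Gamma/(\rho\Gamma')$ is positive and decreasing on $(0,1)$. For $c>0$, the substitution $\Gamma(\rho)=c^2z$ in (3) gives
$$P(c)=\int_1^{c_s^2/c^2}G\big(\Gamma^{-1}(c^2z)\big)\frac{dz}{z\sqrt{z-1}} .$$
As $c$ increases, the integrand decreases and the interval shrinks. So $P$ is strictly decreasing on $(0,c_s)$. Since $P$ is odd, (S) holds at every subsonic speed. ∎

## References

[AC] M. Á. Alejo, A. J. Corcho, *Orbital stability of the black soliton for the quintic Gross–Pitaevskii equation*, arXiv:2003.09994.

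[BCDM] J. Bae, S. Cuccagna, D. Del Santo, M. Maeda, *The asymptotic stability of the stable solitons of the generalized good Boussinesq equation*, arXiv:2610.25939.

[Be1] J. Berthoumieu, *Orbital stability of a chain of dark solitons for general nonintegrable Schrödinger equations with non-zero condition at infinity*, Nonlinearity 38 (2025).

[Be2] J. Berthoumieu, *Asymptotic stability of travelling waves for general nonlinear Schrödinger equations with non-zero condition at infinity*, arXiv:2504.03547.

[Be3] J. Berthoumieu, *Construction of a multi-soliton-like solutions for non-integrable Schrödinger equations with non-trivial far field*, arXiv:2603.29906.

[BGSS] F. Béthuel, P. Gravejat, J.-C. Saut, D. Smets, *Orbital stability of the black soliton for the Gross–Pitaevskii equation*, Indiana Univ. Math. J. 57 (2008).

[BGS1] F. Béthuel, P. Gravejat, D. Smets, *Stability in the energy space for chains of solitons of the one-dimensional Gross–Pitaevskii equation*, Ann. Inst. Fourier 64 (2014).

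[BGS2] F. Béthuel, P. Gravejat, D. Smets, *Asymptotic stability in the energy space for dark solitons of the Gross–Pitaevskii equation*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[Ch1] D. Chiron, *Travelling waves for the nonlinear Schrödinger equation with general nonlinearity in dimension one*, Nonlinearity 25 (2012).

[Ch2] D. Chiron, *Stability and instability for subsonic traveling waves of the nonlinear Schrödinger equation in dimension one*, Anal. PDE 6 (2013).

[CL] E. Coddington, N. Levinson, *Theory of Ordinary Differential Equations*, McGraw-Hill, 1955.

[CGP] C. Collot, P. Germain, E. Pacherie, *Absence of embedded spectrum for nonlinear Schrödinger equations linearized around one dimensional ground states*, arXiv:2503.02957.

[Co] W. A. Coppel, *Dichotomies in Stability Theory*, Lecture Notes in Math. 629, Springer, 1978.

[CJ] S. Cuccagna, R. Jenkins, *On the asymptotic stability of N-soliton solutions of the defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 343 (2016).

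[DG] L. Di Menza, C. Gallo, *The black solitons of one-dimensional NLS equations*, Nonlinearity 20 (2007).

[Ga] C. Gallo, *Schrödinger group on Zhidkov spaces*, Adv. Differential Equations 9 (2004); *The Cauchy problem for defocusing nonlinear Schrödinger equations with non-vanishing initial data at infinity*, Comm. PDE 33 (2008).

[GS] P. Gravejat, D. Smets, *Asymptotic stability of the black soliton for the Gross–Pitaevskii equation*, Proc. London Math. Soc. 111 (2015).

[HM] J. Holmer, N. Malik, *Direct virial estimates and asymptotic stability of gray solitons*, arXiv:2611.40174.

[Ki] T. Kim, *Absence of non-threshold embedded eigenvalues for nonlinear Schrödinger equations*, arXiv:2610.26111.

[LQ] E. Le Quiniou, *Orbital stability of black solitons for quasilinear Schrödinger equations with nonzero conditions at infinity*, arXiv:2605.13629.

[Li] Z. Lin, *Stability and instability of traveling solitonic bubbles*, Adv. Differential Equations 7 (2002).

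[MM] Y. Martel, F. Merle, *Asymptotic stability of solitons for subcritical generalized KdV equations*, Arch. Ration. Mech. Anal. 157 (2001).

[MMT] Y. Martel, F. Merle, T.-P. Tsai, *Stability and asymptotic stability in the energy space of the sum of N solitons for subcritical gKdV equations*, Comm. Math. Phys. 231 (2002).
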